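\documentclass{amsart}
\usepackage{amssymb,amsmath}
\renewcommand{\baselinestretch}{1.1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sha}{Sh}
\DeclareMathOperator{\Pic}{Pic}

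\title[The Kato--Kuzumaki conjecture in characteristic $p$]{The Kato--Kuzumaki conjecture for finitely generated fields of characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finitely generated field of characteristic $p$ and transcendence degree $r$. A hypersurface of degree $d$ in $\PP^n_K$ has a rational point if $d^{r+1}\leq n$, and the norm map on the Milnor group $K^M_{r+1}$ is onto for every finite extension of $K$. A conjecture of Kato and Kuzumaki interpolates between these two facts: if $i+q\geq r+1$ and $d^i\leq n$, then $K^M_q(K)$ should be generated by norms from the fields over which the hypersurface has a point.

We prove this conjecture for every $r$, including its $p$-primary part. We also prove it for the local fields of characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

Over a field $K$ of characteristic $p$, the $p^n$-torsion of the Brauer group is generated by the Artin--Schreier--Witt symbols $[a,b)_{p^n}$, and such a symbol vanishes exactly when $b$ is a norm from $K(\wp^{-1}(a))$. (See [B, Propositions 1.1 and 1.2].) So the vanishing of the $p$-primary Brauer group is a statement about norms. This paper is about the analogous statements in higher degree.

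Kato identified the $p$-torsion of $\Br(K)$ with a quotient of $\Omega^1_K$, and Beli [B] gives a version of this for $p^n$-torsion, using Witt vectors. The same quotient can be formed in every degree:
$$H^{q+1}_p(K)=\coker\bigl(C^{-1}-1:\Omega^q_K\to\Omega^q_K/d\Omega^{q-1}_K\bigr).$$
The \emph{dimension} of $K$ is the least $\delta$ such that ${\rm cd}_\ell K\leq\delta$ for all primes $\ell\neq p$, $[K:K^p]\leq p^\delta$, and $H_p^{\delta+1}(L)=0$ for all finite $L/K$. A finitely generated field of transcendence degree $r$ over $\FF_p$ has dimension $r+1$. A local field of characteristic $p$ has dimension $2$.

\begin{definition}
If $Y$ is a scheme locally of finite type over $K$, then $N_q(Y/K)$ is the subgroup of the Milnor group $K^M_q(K)$ generated by the groups $\N_{K(y)/K}K^M_q(K(y))$, where $y$ runs over the closed points of $Y$.

For $i,q\geq0$, the field $K$ is $C_i^q$ if $N_q(Z/L)=K^M_q(L)$ for every finite extension $L/K$ and every hypersurface $Z\subset\PP^n_L$ of degree $d\geq1$ with $d^i\leq n$.
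\end{definition}

These properties were introduced by Kato and Kuzumaki [KK]. The property $C_i^0$ is the usual property $C_i$, with zero-cycles of degree $1$ in place of points. At the other end, $C_0^q$ says that all norm maps on $K^M_q$ are onto. By [KK] and the norm residue theorem,
\begin{equation}\label{C0}
K\text{ is }C_0^q\quad\text{if and only if}\quad\dim K\leq q.
\end{equation}
Kato and Kuzumaki conjectured that $K$ is $C_i^q$ if and only if $\dim K\leq i+q$.

For arbitrary fields this is false, by examples of Merkurjev [M] and of Colliot-Th\'el\`ene and Madore [CM]. Their fields are infinite towers of function fields, and the question remained open for the fields of arithmetic and geometry. Wittenberg [W] proved $C_1^1$ for $p$-adic fields and totally imaginary number fields, and its prime-to-$p$ part for local fields of characteristic $p$. Izquierdo [I] proved the conjecture for $\mathbb C(x_1,\ldots,x_m)$ and $\mathbb C(x_1,\ldots,x_m)((t))$. Gambardella and Kartas [GK] proved it for $\mathbb C(x_1,\ldots,x_m)((t_1))\cdots((t_n))$, and for the perfect closures of $\overline\FF_p(x_1,\ldots,x_m)((t_1))\cdots((t_n))$ and $\FF_p((t_1))\cdots((t_n))$.

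We prove the conjecture for all finitely generated fields of characteristic $p$ and for all local fields of characteristic $p$ (Theorem \ref{main}). As far as we know, it was open for every finitely generated field with $r\geq2$, and its $p$-primary part was open for global and local fields.

Following [ELW] and [W], we deduce it from a statement about Euler characteristics. For a proper $K$-scheme $X$, let $e(X)$ be the greatest common divisor of the numbers $\chi(X,\cF)$, with $\cF$ coherent. We show that if $K$ is finitely generated of transcendence degree $r$ and $e(X)=1$, then $N_r(X/K)=K^M_r(K)$ (Theorem \ref{euler}). The $p$-primary part is proved in \S2, with the Frobenius map. For a prime $\ell\neq p$ we use induction on $r$. The inductive step is a theorem on norms in function fields of one variable over henselian fields of arbitrary rank, proved in \S4. It combines a form of the local-global principle for norms of Kato and Saito [KS], which is also used in [W], with patching along a special fibre, in the spirit of Harbater, Hartmann and Krashen [HHK]. Resolution of singularities is not needed.

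From now on all fields have characteristic $p$. The group $K^M_q(K)/N_q(Y/K)$ is killed by the degree of any closed point of $Y$. So, if $Y\neq\emptyset$, it is zero if and only if the group
$$Q_q(Y/K)=K^M_q(K)/\bigl(N_q(Y/K)+\ell K^M_q(K)\bigr)$$
is zero for each prime $\ell$. The prime will be clear from the context. For an extension $L/K$ we write $Q_q(Y/L)$ for $Q_q(Y_L/L)$. We say that $Y$ is \emph{$\ell$-split over $L$} if $Y_L$ has a closed point of degree prime to $\ell$.

We record three standard facts.

\begin{proposition}\label{formal}
(i) Restriction, norms, and multiplication by elements of $K^M_j(K)$ induce maps between the groups $Q_q$.

(ii) If $L/K$ is finite and $Y$ is $\ell$-split over $L$, then all norms from $L$ vanish in $Q_q(Y/K)$.

(iii) If $L$ is a union of finite extensions of $K$ of degree prime to $\ell$, then $Q_q(Y/K)\to Q_q(Y/L)$ is injective.
\end{proposition}
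\begin{proof}
(i) follows from the base change formula, the transitivity of norms and the projection formula [GS, Chapter 7]. In (ii) we have $Q_q(Y/L)=0$. In (iii), a relation over $L$ involves finitely many closed points and symbols, so it holds over a finite subextension. Then we take the norm to $K$.
\end{proof}

\begin{proposition}\label{pind}
If $[K:K^p]=p^r$ and $q\leq r$, then $K^M_q(K)$ is generated by the symbols $\{a_1,\ldots,a_q\}$ with $p$-independent entries.

If moreover $K$ is finitely generated, and $K_0$ is the algebraic closure of $\FF_p(a_1,\ldots,a_q)$ in $K$ for such a symbol, then $K_0$ is finitely generated of transcendence degree $q$ and $K/K_0$ is regular.
\end{proposition}
\begin{proof}
For $j\leq r$ the subfield $K^p(a_1,\ldots,a_{j-1})$ is proper, so each element of $K^\times$ is a quotient of two elements outside it. The first claim follows by multilinearity. For the second, complete $a_1,\ldots,a_q$ to a $p$-basis. This is a separating transcendence basis of $K/\FF_p$, so $K/K_0$ is separable.
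\end{proof}

\begin{proposition}\label{koszul}
If $X\subset\PP^m_K$ is defined by forms of positive degrees $d_1,\ldots,d_c$ with $\sum d_j\leq m$, then $e(X)=1$.
\end{proposition}
\begin{proof}
We have $\chi(\PP^m,\cO(-j))=0$ for $1\leq j\leq m$. So the Koszul complex of the forms has Euler characteristic $1$. Its homology sheaves are coherent $\cO_X$-modules.
\end{proof}

\section{A key lemma}

This section settles the prime $p$. We use the classical fact that the Frobenius push-forward behaves like an Adams operation on the Grothendieck group $G_0(X)$ of coherent sheaves. For related comparisons between Euler characteristics and degrees of zero-cycles see [H] and [ELW].

\begin{lemma}\label{frob}
Let $X$ be proper over a perfect field $k$. If $p\nmid e(X)$, then $X$ is $p$-split over $k$.
\end{lemma}
\begin{proof}
Let $T_j\subset G_0(X)$ be generated by the sheaves with support of dimension $\leq j$. It is also generated by the classes $[\cO_Z]$, with $Z\subset X$ integral of dimension $\leq j$.

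The absolute Frobenius $F:X\to X$ is finite and is the identity on points. If $Z$ is integral of dimension $j$, then $F_*\cO_Z$ has generic rank $[k(Z):k(Z)^p]=p^j$. Hence $F_*-p^j$ maps $T_j$ into $T_{j-1}$. So for any coherent $\cF$ the class
$$z=(F_*-p)(F_*-p^2)\cdots(F_*-p^{\dim X})[\cF]$$
lies in $T_0$, and $\chi(z)$ is the degree of a zero-cycle.

The space $H^i(X,F_*\cF)$ is $H^i(X,\cF)$ with $k$ acting through its Frobenius. Since $k$ is perfect, $F_*$ preserves $\chi$. Thus $\chi(z)=\chi(X,\cF)\prod_j(1-p^j)$, which is prime to $p$ for a suitable $\cF$.
\end{proof}

\begin{corollary}\label{ppart}
Let $K$ be any field with $[K:K^p]=p^r$, and let $X$ be proper over $K$ with $p\nmid e(X)$. Then $Q_r(X/K)=0$ for $\ell=p$.
\end{corollary}
\begin{proof}
By Lemma \ref{frob}, $X$ is $p$-split over the perfect closure of $K$, hence over $L=K^{1/p^m}$ for some $m$. Let $a_1,\ldots,a_r$ be a $p$-basis of $K$. Then $L=K(a_1^{1/p^m},\ldots,a_r^{1/p^m})$, and the projection formula, applied to one entry at a time, gives
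$$\{a_1,\ldots,a_r\}=\N_{L/K}\{a_1^{1/p^m},\ldots,a_r^{1/p^m}\}.$$
We conclude by Propositions \ref{formal}(ii) and \ref{pind}.
\end{proof}

\section{Test fields and admissible schemes}

In this section and the next, $\ell\neq p$ is a fixed prime. Valuations may have any rank and may be trivial.

A field is \emph{pseudo algebraically closed} (PAC) if every geometrically integral variety over it has a rational point. We use the following facts from [FJ, Chapter 11]. Infinite algebraic extensions of finite fields are PAC, and so are algebraic extensions of PAC fields. A PAC field is infinite, its absolute Galois group has cohomological dimension $\leq1$, and it is existentially closed in each of its regular extensions.

\begin{definition}
A \emph{test field} is a field with a henselian valuation whose value group is $\ell$-divisible and whose residue field is PAC.

A scheme $Y$, locally of finite type over $K$, is \emph{admissible} if it is $\ell$-split over every test field containing $K$.
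\end{definition}

\begin{remarks}\label{rem}
(1) If $\Gamma\subset\Gamma'$ are torsion-free groups, $\Gamma$ is $\ell$-divisible and $\Gamma'/\Gamma$ is torsion, then $\Gamma'$ is $\ell$-divisible. So algebraic extensions of test fields are test fields.

(2) The test fields in the definition may be transcendental over $K$. An admissible scheme is nonempty, and it stays admissible over any extension of $K$.

(3) We allow $Y$ to be an infinite disjoint union of varieties. This is needed in Proposition \ref{induction}.
\end{remarks}

The next proof uses a theorem of Kuhlmann [Ku, Theorem 1.4]: if $F\subset L$ are tame valued fields, and the value group and the residue field of $F$ are existentially closed in those of $L$, then $F$ is existentially closed in $L$. A henselian field whose finite extensions all have degree prime to $p$ is tame. The idea of combining tame fields with Euler characteristics of models comes from [GK].

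\begin{proposition}\label{adm}
If $X$ is proper over $K$ and $\ell\nmid e(X)$, then $X$ is admissible.
\end{proposition}
\begin{proof}
For a field $F$, let $F^{(\ell)}\subset\overline F$ be the fixed field of an $\ell$-Sylow subgroup of ${\rm Aut}(\overline F/F)$. It is a union of extensions of $F$ of degree prime to $\ell$, and its own finite extensions have $\ell$-power degree. So it is enough to show that $X(F)\neq\emptyset$ when $F\supset K$ is a test field with $F=F^{(\ell)}$. Such a field is tame and has divisible value group. Its residue field $k_0$ is PAC and satisfies $k_0=k_0^{(\ell)}$. In particular $k_0$ is perfect.

For a proper $k_0$-scheme $V$, let $B(V)$ be the set of points $x\in V$ such that $k_0$ is algebraically closed in $k_0(x)$. If $x\notin B(V)$, then a dense open subset of $\overline{\{x\}}$ misses $B(V)$. So $B(V)$ is closed in the constructible topology, hence compact. Also
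\begin{equation}\label{B}
\ell\nmid e(V)\quad\Longrightarrow\quad B(V)\neq\emptyset.
\end{equation}
Indeed, $G_0(V)$ is generated by the structure sheaves of the normalizations of the subvarieties $\overline{\{x\}}$. The Euler characteristic of such a normalization is divisible by the degree of the algebraic closure of $k_0$ in $k_0(x)$, and this degree is a power of $\ell$.

If the valuation is trivial, then by \eqref{B} $X_F$ contains a geometrically integral variety, and we are done. Assume that it is nontrivial, with valuation ring $\cO$. Among the integral proper $F$-schemes $Z$ which map to $X_F$ and satisfy $\ell\nmid\chi(Z,\cO_Z)$, choose one of least dimension. If $Z'\to Z$ is proper and birational, with $Z'$ integral, then the direct image of $[\cO_{Z'}]$ differs from $[\cO_Z]$ by classes of smaller dimension. By minimality, $\ell\nmid\chi(Z',\cO_{Z'})$.

Consider the integral projective flat $\cO$-schemes $\cZ$ with function field $F(Z)$ whose generic fibre dominates $Z$. They form a cofiltered system. Each is finitely presented [St, Tag 053E], so the structure sheaves of its generic fibre and of its special fibre $\cZ_0$ have the same Euler characteristic. By \eqref{B} and compactness, there is a compatible family of points $x_{\cZ}\in B(\cZ_0)$. Every element of $F(Z)$ defines a morphism $\cZ\to\PP^1_\cO$ for some $\cZ$. So the union of the local rings at the points $x_\cZ$ is a valuation ring of $F(Z)$ dominating $\cO$, and $k_0$ is algebraically closed in its residue field.

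Let $L=(F(Z)^h)^{(\ell)}$, where $h$ denotes the henselization. It is tame. We have only made residue extensions of degree prime to $\ell$, so $k_0$ is still algebraically closed in the residue field of $L$. That residue field is therefore regular over $k_0$. A nontrivial divisible ordered group is existentially closed in every ordered abelian group containing it. By Kuhlmann's theorem, $F$ is existentially closed in $L$. Since $X(L)\neq\emptyset$, we get $X(F)\neq\emptyset$.
\end{proof}

\begin{lemma}\label{local}
Let $F$ be henselian, with PAC residue field and value group $\Gamma$ satisfying $[\Gamma:\ell\Gamma]\leq\ell$. If $Y$ is admissible over $F$, then $Q_1(Y/F)=0$.
\end{lemma}
\begin{proof}
If $\Gamma=\ell\Gamma$, then $F$ is a test field and there is nothing to prove. Otherwise $F^\times$ is generated by the elements $b$ whose value is not in $\ell\Gamma$. For such a $b$, choose compatible roots $\beta_m$ with $\beta_m^{\ell^m}=-b$. The extension $F(\beta_m)/F$ is totally ramified of degree $\ell^m$, and $\bigcup_mF(\beta_m)$ is a test field. So $Y$ is $\ell$-split over some $F(\beta_m)$. As $b$ is the norm of $-\beta_m$, it vanishes in $Q_1(Y/F)$.
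\end{proof}

\begin{lemma}\label{smooth}
Let $Y$ be admissible over $E$, and let $R$ be a valuation ring of $E$, with residue field $\kappa$. There is a smooth affine $R$-scheme $\cD$ such that $\cD_\kappa$ is geometrically integral and $Y$ is $\ell$-split over every field $F\supset E$ with $\cD(F)\neq\emptyset$.
\end{lemma}
\begin{proof}
The function field $\kappa_1$ of a geometrically integral $\kappa$-variety is finite and separable over some $\kappa(t_1,\ldots,t_n)$. Take the Gauss extension of $R$ to $E(t_1,\ldots,t_n)$, henselize it, and pass to the unramified extension with residue field $\kappa_1$. This gives a henselian valuation ring with the same value group as $R$, which is a filtered colimit of smooth $R$-algebras. By transfinite iteration we get a ring $R'$ with the same properties, whose residue field $\kappa'$ is PAC and regular over $\kappa$.

We only use the lemma when the value group of $R$ is $\ell$-divisible, and we take this as part of its hypothesis. Then $E'=R'\otimes_RE$, the fraction field of $R'$, is a test field. So $Y_{E'}$ has a closed point of some degree $m$ prime to $\ell$. This point descends to a finite stage of the colimit. That is, there are a smooth affine $R$-scheme $\cD$, a morphism $\Spec R'\to\cD$, a finite locally free $T\to\cD_E$ of degree $m$, and an $E$-morphism $T\to Y$. The fibre of $T$ over any $F$-point of $\cD$ has a point of degree prime to $\ell$, so $Y$ is $\ell$-split over $F$.

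Finally, remove the components of $\cD_\kappa$ which do not contain the image of $\Spec\kappa'$. The remaining component is smooth and has a point in a regular extension of $\kappa$, so it is geometrically integral.
\end{proof}

\noindent{\bf Note.} As said in its proof, Lemma \ref{smooth} is asserted, and used below, only for valuation rings $R$ with $\ell$-divisible value group.

\section{Function fields in one variable}

We will show that $Q_1(Y/E)=0$ when $Y$ is admissible and $E$ is a function field in one variable over a test field. The first two lemmas concern the residue fields which occur.

In these two lemmas $k_0$ is a perfect PAC field containing $\mu_\ell$, and $\kappa$ is the function field of a smooth projective geometrically connected curve over $k_0$. For a place $P$ of $\kappa/k_0$ we denote by $\kappa_P$ the henselization. A \emph{permutation module} is a discrete Galois module over $\FF_\ell$ with a basis, possibly infinite, which is permuted by the Galois group.

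\begin{lemma}\label{bertini}
Let $D$ be a smooth affine geometrically integral $\kappa$-variety, and let $\lambda$ be a finite separable extension of $\kappa\overline k_0$. Then $D$ has a closed point whose residue field is separable over $\kappa$ and linearly disjoint from $\lambda$ over $\kappa$.
\end{lemma}
\begin{proof}
Spread $D$ out to a smooth morphism $D_0\to V$ of affine $k_0$-varieties, where $V$ is a curve with function field $\kappa$. We may assume that $\lambda$ is the function field of a finite \'etale cover $V'\to V_{\overline k_0}$. The variety $D'=D_0\times_VV'$ is irreducible, of dimension $\dim D+1$.

Embed $D_0$ in an affine space, and let $H$ be a general affine subspace of codimension $\dim D$. As $k_0$ is infinite, we can take $H$ over $k_0$. By Bertini's irreducibility theorem [J, Th\'eor\`eme 6.3], the preimage of $H$ in $D'$ is an irreducible curve. Also, $H$ meets a fixed nonempty fibre of $D_0\to V$ transversally in a nonempty set. So $D_0\cap H$ is irreducible and generically \'etale over $V$. Its generic point has the required properties.
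\end{proof}

\begin{lemma}\label{pac}
Let $\cA$ be a discrete Galois module over $\kappa$, killed by $\ell$. Assume that for every finite separable $\lambda/\kappa\overline k_0$ there is a finite separable $\kappa_1/\kappa$, linearly disjoint from $\lambda$, over which $\cA$ is a direct summand of a permutation module. Then:

(i) $H^2(\kappa,\cA)\to\prod_PH^2(\kappa_P,\cA)$ is injective.

(ii) $H^1(\kappa,\cA)\to\bigoplus_{P\in S}H^1(\kappa_P,\cA)$ is onto for every finite set of places $S$.
\end{lemma}
\begin{proof}
Fix $S$. For a module $\cB$, let $H^*(\kappa,S;\cB)$ be the cohomology of the mapping fibre of $R\Gamma(\kappa,\cB)\to\bigoplus_{P\in S}R\Gamma(\kappa_P,\cB)$, and put
$$\Sha(\cB)=\ker\Bigl(H^2(\kappa,S;\cB)\to\prod_{P\notin S}H^2(\kappa_P,\cB)\Bigr).$$
The cokernel in (ii) is a subgroup of $\Sha(\cA)$, and the quotient is the kernel in (i). So we must show that $\Sha(\cA)=0$.

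{\em Step 1.} $\Sha$ vanishes on permutation modules, hence on their direct summands. By Shapiro's lemma it is enough to check (i) and (ii) for $\mu_\ell$ over a finite extension of $\kappa$. Then (ii) is weak approximation. The kernel in (i) lies in the Brauer group of a smooth projective curve $C_1$ over a perfect PAC field $k_1$. This group is zero, because $\Br(k_1)=0$ and $H^1(k_1,\Pic\overline C_1)=0$.

{\em Step 2.} Let $V$ be a nonempty open subset of the curve, disjoint from $S$, and let $\cF$ be a constructible sheaf of $\FF_\ell$-modules on $V$, with generic stalk $\cF_\kappa$. The complex $R\Gamma_c(V,\cF)$ is the mapping fibre of $R\Gamma(V,\cF)\to\bigoplus_{P\notin V}R\Gamma(\kappa_P,\cF_\kappa)$. A class in $H^2(V,\cF)$ vanishes on the henselian local ring at each $P\in V$, since $k_0(P)$ has cohomological dimension $\leq1$. So there is a natural map
$$H^2_c(V,\cF)\to\Sha(\cF_\kappa).$$

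Let $x\in\Sha(\cA)$. It comes from $H^2(\kappa,S;\cB)$ for a finite submodule $\cB\subset\cA$. By what we just saw, this lift vanishes at almost all places. After enlarging $\cB$, it lies in $\Sha(\cB)$. Choose $V$ so small that $\cB$ is locally constant on $V$ and the lift extends to $V$. Since the lift vanishes at the places outside $V\cup S$, it comes from a class $x_c\in H^2_c(V,\cB)$.

{\em Step 3.} A bar denotes base change to $\overline k_0$. Let $\cB^\vee$ be the dual of $\cB$. The group $H^1(\overline V,\cB^\vee)$ is finite. So there is a finite quotient $\Pi$ of $\pi_1(\overline V)$ through which the action on $\cB$ factors and from which all of $H^1(\overline V,\cB^\vee)$ is inflated. Let $\lambda$ be the corresponding extension of $\kappa\overline k_0$, and take $\kappa_1$ as in the hypothesis. Let $\rho:V_1\to V$ be the normalization of $V$ in $\kappa_1$.

By linear disjointness, $\overline V_1$ is connected and $\pi_1(\overline V_1)\to\Pi$ is onto. So $\rho^*:H^j(\overline V,\cB^\vee)\to H^j(\overline V_1,\cB^\vee)$ is bijective for $j=0$ and injective for $j=1$. By Poincar\'e duality, the trace $\rho_*\rho^*\cB\to\cB$ induces a bijection on $H^2_c(\overline V,-)$ and a surjection on $H^1_c(\overline V,-)$. Since $k_0$ has cohomological dimension $\leq1$, the functor $H^1(k_0,-)$ is right exact, and we have exact sequences
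$$0\to H^1(k_0,H^1_c(\overline V,\cF))\to H^2_c(V,\cF)\to H^0(k_0,H^2_c(\overline V,\cF))\to0.$$
Hence $H^2_c(V,\rho_*\rho^*\cB)\to H^2_c(V,\cB)$ is onto. By lifting $x_c$, we see that $x$ is in the image of $\Sha(\Ind_{\kappa_1}^\kappa\cB)$, hence in the image of $\Sha(\Ind_{\kappa_1}^\kappa\cA)$. The last group is zero by Step 1.
\end{proof}

We now fix some notation. Let $(k,v)$ be a perfect test field containing $\mu_\ell$, with valuation ring $\cO$ and residue field $k_0$. Let $E/k$ be finitely generated of transcendence degree $1$, and let $Y$ be admissible over $E$. Put $\cP=\mu_\ell\otimes\ZZ[Y(\overline E)]$. This is a permutation module over $E$. The augmentation gives an exact sequence
\begin{equation}\label{seq}
0\to\cK\to\cP\to\mu_\ell\to0.
\end{equation}
Let $F/E$ be separable algebraic. By Shapiro's lemma and Kummer theory, the cokernel of $H^1(F,\cP)\to H^1(F,\mu_\ell)$ is $Q_1(Y/F)$. (Inseparable degrees do not matter, as $\ell\neq p$.) So $Q_1(Y/F)$ embeds in $H^2(F,\cK)$. If $Y$ is $\ell$-split over $F$, then \eqref{seq} splits over $F$. We fix $a\in E^\times$ and denote by $\xi$ its image in $H^2(E,\cK)$.

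For a valuation $w$ of $E$ extending $v$, let $E_w$ be the henselization and $\kappa_w$ the residue field. We call $w$ \emph{divisorial} if $\kappa_w/k_0$ is transcendental. In that case $w$ extends the Gauss valuation of some subfield $k(t)$. So its value group is $\ell$-divisible, and $\kappa_w$ is a function field in one variable over a finite extension of $k_0$. For a place $P$ of $\kappa_w/k_0$, let $E_{w,P}$ be the unramified extension of $E_w$ with residue field $(\kappa_w)_P$.

The rings of two distinct divisorial valuations are incomparable, because a nontrivial valuation of $\kappa_w/k_0$ has residue field algebraic over $k_0$. We will use [EP, Lemma 3.2.6 and Theorem 3.2.7]: the intersection of finitely many incomparable valuation rings of a field is semilocal, has these rings as its localizations at the maximal ideals, and maps onto the product of their residue fields.

\begin{lemma}\label{val}
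(i) $\xi$ vanishes over $E_w$ for every $w$ extending $v$.

(ii) If $w$ is divisorial and $S$ is a finite set of places of $\kappa_w$, then $H^1(E_w,\cK)\to\bigoplus_{P\in S}H^1(E_{w,P},\cK)$ is onto.

(iii) For any finite set of pairs $(w,P)$ with $w$ divisorial, the map $H^1(E,\cP)\to\bigoplus H^1(E_{w,P},\cP)$ is onto.
\end{lemma}
\begin{proof}
If $w$ is not divisorial, then $\kappa_w$ is PAC. By Abhyankar's inequality, $wE^\times/vk^\times$ has rational rank $\leq1$. By Remark \ref{rem}(1), $wE^\times$ is then an extension of a subgroup of $\mathbb Q$ by an $\ell$-divisible group. So Lemma \ref{local} applies to $E_w$ and gives (i).

Let $w$ be divisorial. The inertia group $I$ of $E_w$ has order prime to $\ell$, since the value group is $\ell$-divisible. So, with $\cA=\cK^I$,
$$H^j(E_w,\cK)=H^j(\kappa_w,\cA),\qquad H^j(E_{w,P},\cK)=H^j((\kappa_w)_P,\cA).$$
We check the hypothesis of Lemma \ref{pac}. Take $\cD$ as in Lemma \ref{smooth}, for the ring of $w$. Given $\lambda$, Lemma \ref{bertini} provides a point of $\cD_{\kappa_w}$ with separable residue field $\kappa_1$, linearly disjoint from $\lambda$. By Hensel's lemma, $\cD$ has a point in the unramified extension of $E_w$ with residue field $\kappa_1$. So \eqref{seq} splits over this extension. Thus, over $\kappa_1$, $\cA$ is a direct summand of the permutation module $\cP^I$.

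Now Lemma \ref{pac}(ii) gives (ii). Lemma \ref{local} applies to $E_{w,P}$, with the composite of $w$ and $P$ as its valuation. So $\xi$ vanishes over every $E_{w,P}$, and Lemma \ref{pac}(i) gives (i).

For (iii), Shapiro's lemma reduces us to the following claim. If $E'/E$ is finite and separable, and we are given finitely many pairs $(w',P')$ for $E'$, then $E'^\times$ maps onto the product of the groups $E'^\times_{w',P'}/\ell$. As the value group of $w'$ is $\ell$-divisible, reduction of units identifies $E'^\times_{w',P'}/\ell$ with $(\kappa_{w'})_{P'}^\times/\ell$. By weak approximation, for each $w'$ there is an element of $\kappa_{w'}^\times$ with the prescribed classes. The $w'$ are incomparable, so a single element of $E'$ has all these residues.
\end{proof}

By a \emph{model} we mean the normalization $\cX$ of an integral projective flat $\cO$-scheme with function field $E$. It need not be of finite type. Let $C$ be its reduced special fibre. For $x\in C$, let $E_x=\cO^h_{\cX,x}\otimes_{\cO_{\cX,x}}E$ be the fraction field of the henselian local ring.

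\begin{lemma}\label{model}
(i) $C$ is a projective curve over $k_0$. The local rings of $\cX$ at the generic points of $C$ are the rings of divisorial valuations.

(ii) $Y$ is $\ell$-split over $E_x$ for all but finitely many closed points $x\in C$.

(iii) There is a model such that $\xi$ vanishes over $E_x$ for all $x\in C$.
\end{lemma}
\begin{proof}
(i) Let $\cX$ be the normalization of $\cX'$. The special fibre $\cX'_0$ has pure dimension $1$ [St, Tag 00QK]. The local ring of $\cX'$ at a generic point of $\cX'_0$ dominates the Gauss valuation ring of some $k(t)$. So only finitely many valuation rings of $E$ dominate it, and they are divisorial. Their intersection is its integral closure. Hence $\cX$ has finitely many points $\eta$ over the generic points of $\cX'_0$, and its local rings there are these valuation rings.

Write $\cX$ as the limit of the integral schemes which are finite and birational over $\cX'$. Their special fibres also have pure dimension $1$. So in each of them the image of a given $x\in C$ is a specialization of the image of some $\eta$. There are finitely many $\eta$, so one of them works at every stage. Thus the points $\eta$ are all the generic points of $C$. It follows that $C$ lies between $\cX'_0$ and its normalization in the fields $k_0(\eta)$. So $C$ is finite over $\cX'_0$.

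(ii) Take $\cD$ as in Lemma \ref{smooth} for $R=\cO_{\cX,\eta}$, and spread it out to a smooth scheme over a neighbourhood of $\eta$. Its fibre at almost every closed point $x\in\overline{\{\eta\}}$ is geometrically integral, so it has a point over the PAC field $k_0(x)$. By Hensel's lemma, $\cD(E_x)\neq\emptyset$.

(iii) Let $B(\cX)$ be the set of $x\in C$ such that $\xi$ does not vanish over $E_x$. By Lemma \ref{val}(i) it contains no generic point $\eta$. So $\xi$ vanishes on the generic points of an \'etale neighbourhood of $\eta$ with trivial residue extension. This neighbourhood has a section over a dense open subset of $\overline{\{\eta\}}$, and no point of that subset is in $B(\cX)$. Hence $B(\cX)$ is finite.

The sets $B(\cX)$ form a cofiltered system. If none is empty, there is a compatible family of points $x_\cX\in B(\cX)$. As in Proposition \ref{adm}, the union of their local rings is the ring of a valuation $w$ extending $v$. The field $E_w$ is the colimit of the fields $E_{x_\cX}$. So $\xi$ does not vanish over $E_w$, contrary to Lemma \ref{val}(i).
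\end{proof}

\begin{theorem}\label{curve}
Let $E$ be finitely generated of transcendence degree $1$ over a test field $k$. If $Y$ is admissible over $E$, then $Q_1(Y/E)=0$.
\end{theorem}
\begin{proof}
By Proposition \ref{formal}(iii) we may assume that $k$ is perfect and contains $\mu_\ell$. With the notation above, we must show that $\xi=0$. Choose a model $\cX$ as in Lemma \ref{model}(iii).

Let $j:\Spec E\to\cX$ and $\iota:C\to\cX$ be the natural maps. For a torsion Galois module $\cB$ over $E$, put $\Psi\cB=\iota^*Rj_*\cB$. We have $H^*(E,\cB)=H^*(C,\Psi\cB)$. This is the proper base change theorem over the henselian ring $\cO$ [SGA4, XII, \S5], together with the fact that direct image by an integral morphism is exact and commutes with base change.

For $x\in C$, the cohomology of $\Psi\cB$ on $\Spec\cO^h_{C,x}$ is $H^*(E_x,\cB)$. If $x$ is closed, the other points of this spectrum are the branches of $C$ at $x$. They correspond to the pairs $(w,P)$, where $w$ is the valuation of a component of $C$ and $P$ is a place of $\kappa_w$ centred at $x$. The cohomology of $\Psi\cB$ at such a point is $H^*(E_{w,P},\cB)$. So we have exact sequences of cohomology with supports
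\begin{gather}
\bigoplus_wH^1(E_w,\cB)\xrightarrow{\partial}\bigoplus_xH^2_x(C,\Psi\cB)\to H^2(E,\cB)\to\bigoplus_wH^2(E_w,\cB),\label{glob}\\
H^1(E_x,\cB)\to\bigoplus_{(w,P)\text{ at }x}H^1(E_{w,P},\cB)\to H^2_x(C,\Psi\cB)\to H^2(E_x,\cB).\label{loc}
\end{gather}
In \eqref{glob}, $w$ runs over the components and $x$ over the closed points of $C$.

Let $\Delta_x(\cB)\subset H^2_x(C,\Psi\cB)$ be the cokernel of the first map in \eqref{loc}. It is an additive functor of the restriction of $\cB$ to $E_x$. The map $\partial$ takes values in $\bigoplus_x\Delta_x(\cB)$ and is given, up to sign, by restriction to the branches.

Take $\cB=\cK$. Since $\xi$ vanishes over each $E_w$, it is the image of a family $(\xi_x)$ in \eqref{glob}. The image of $\xi_x$ in $H^2(E_x,\cK)$ is the restriction of $\xi$, which is zero. So $\xi_x\in\Delta_x(\cK)$. It remains to show that $\partial$ maps onto $\bigoplus_x\Delta_x(\cK)$.

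By Lemma \ref{val}(iii), $\Delta_x(\cP)=0$ for all $x$. By Lemma \ref{model}(ii), there is a finite set $\Sigma$ such that \eqref{seq} splits over $E_x$ for $x\notin\Sigma$. For these $x$, $\Delta_x(\cK)$ is a direct summand of $\Delta_x(\cP)$, so it is zero. There are finitely many branches at the points of $\Sigma$. So Lemma \ref{val}(ii) shows that $\partial$ maps onto $\bigoplus_{x\in\Sigma}\Delta_x(\cK)$. Hence $\xi=0$.
\end{proof}

\section{The main theorem}

We first pass from one variable to any number of variables. The reason for working with admissible schemes is that the condition ``$a$ vanishes in $Q_1$'' is itself parametrized by an admissible scheme over the field of constants.

\begin{proposition}\label{induction}
Let $\ell\neq p$, and let $K$ be finitely generated of transcendence degree $r$ over $\FF_p$. If $Y$ is admissible over $K$, then $Q_r(Y/K)=0$.
\end{proposition}
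\begin{proof}
We use induction on $r$. If $r=0$, the maximal extension of $K$ of degree prime to $\ell$ is PAC. With the trivial valuation it is a test field, and Proposition \ref{formal}(iii) applies.

Let $r\geq1$. By Proposition \ref{pind} it is enough to treat a symbol $\{a_1,\ldots,a_{r-1},a\}$ with $p$-independent entries. Let $K_0$ be the algebraic closure of $\FF_p(a_1,\ldots,a_{r-1})$ in $K$. Then $K/K_0$ is regular, of transcendence degree $1$. For a field $F\supset K_0$, let $KF$ be the fraction field of the domain $K\otimes_{K_0}F$.

Consider the finitely generated $K_0$-algebras $B$ with the following property: $a$ vanishes in $Q_1(Y/KF)$ for every $K_0$-morphism from $B$ to a field $F$. Let $W$ be the disjoint union of their spectra, one for each isomorphism class. We claim that $W$ is admissible over $K_0$.

Let $F\supset K_0$ be a test field. By Theorem \ref{curve},
$$a=b^\ell\prod_j\N_{A_j/KF}(z_j),$$
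where the $A_j$ are finite extensions of $KF$ with $K$-morphisms $\Spec A_j\to Y$, $z_j\in A_j^\times$ and $b\in(KF)^\times$. The field $KF$ is the colimit of the rings $A=(K\otimes_{K_0}B)[1/g]$, with $B\subset F$ finitely generated and $g\neq0$. So the identity descends to such a ring $A$, with the $A_j$ replaced by finite free $A$-algebras whose spectra map to $Y$, and with $z_j$ and $b$ units.

Expand $g$ in a basis of $K/K_0$, and enlarge $B$ so that one of the coefficients is invertible. Then for every morphism from $B$ to a field $F'$, the image of $g$ in $K\otimes F'$ is nonzero. So the identity specializes along $A\to KF'$. A norm from a finite algebra over a field is a product of norms from its residue fields, so $a$ vanishes in $Q_1(Y/KF')$. Thus $\Spec B$ occurs in $W$, and $W(F)\neq\emptyset$. This proves the claim.

By the induction hypothesis,
$$\{a_1,\ldots,a_{r-1}\}\equiv\sum_j\N_{F_j/K_0}(u_j)\pmod{\ell K^M_{r-1}(K_0)},$$
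where the $F_j$ are residue fields of closed points of $W$. Since $KF_j=K\otimes_{K_0}F_j$, we get
$$\{a_1,\ldots,a_{r-1},a\}\equiv\sum_j\N_{KF_j/K}(u_j\cdot\{a\})\pmod{\ell K^M_r(K)}.$$
But $a$ vanishes in $Q_1(Y/KF_j)$. By Proposition \ref{formal}(i), the sum vanishes in $Q_r(Y/K)$.
\end{proof}

For the rest of the paper, $K$ is either finitely generated of transcendence degree $r$ over $\FF_p$, or a local field of characteristic $p$. In the second case we put $r=1$. In both cases $[K:K^p]=p^r$ and $\dim K=r+1$.

\begin{theorem}\label{euler}
If $X$ is a nonempty proper $K$-scheme, then $K^M_r(K)/N_r(X/K)$ is killed by a power of $e(X)$. In particular, if $e(X)=1$, then $N_r(X/K)=K^M_r(K)$.
\end{theorem}
\begin{proof}
The quotient has finite exponent, so we must show that $Q_r(X/K)=0$ for each prime $\ell\nmid e(X)$. For $\ell=p$ this is Corollary \ref{ppart}. For $\ell\neq p$, $X$ is admissible by Proposition \ref{adm}. If $K$ is finitely generated, we apply Proposition \ref{induction}. If $K$ is local, we apply Lemma \ref{local} to its maximal unramified extension of degree prime to $\ell$, and then Proposition \ref{formal}(iii).
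\end{proof}

By Proposition \ref{koszul}, this already gives $C_1^r$. To get the other properties we apply the counting argument of Tsen and Lang over the field generated by the entries of a symbol, as Izquierdo does over $\mathbb C$ in [I].

\begin{lemma}\label{tsen}
Let $L/L_0$ be a finitely generated regular extension of transcendence degree $s$. Let $Z\subset\PP^n_L$ be a hypersurface of degree $d$, with $d^{s+1}\leq n$. Then there is a projective $L_0$-scheme $X$ with $e(X)=1$, such that $Z(L\otimes_{L_0}F)\neq\emptyset$ for every finite extension $F/L_0$ with $X(F)\neq\emptyset$.
\end{lemma}
\begin{proof}
Choose a transcendence basis $t=(t_1,\ldots,t_s)$ of $L/L_0$ and a basis of $L$ over $L_0(t)$, with $m$ elements. In this basis the equation of $Z$ becomes a system of $m$ forms of degree $d$ in $(n+1)m$ variables. We may assume that their coefficients are polynomials of degree $\leq c$ in each $t_j$.

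Replace each variable by a polynomial of degree $<M$ in each $t_j$, with unknown coefficients. We get at most $m(dM+c)^s$ forms of degree $d$ over $L_0$, in $(n+1)mM^s$ unknowns. Let $X$ be the projective scheme which they define. Since $n+1>d^{s+1}$, for large $M$ we have $(n+1)mM^s>dm(dM+c)^s$. Then $e(X)=1$ by Proposition \ref{koszul}. An $F$-point of $X$ gives a nonzero solution of the equation of $Z$ in the field $L\otimes_{L_0}F$.
\end{proof}

The next lemma is the easy half of the conjecture. The argument is well known, and we include it for completeness.

\begin{lemma}\label{converse}
If $i+q\leq r$, then $K$ is not $C_i^q$.
\end{lemma}
\begin{proof}
Since $C_i^q$ implies $C_{i+1}^q$, we may assume that $i+q=r$. After a finite extension of $K$, there is a finite field $k$ with $k(t_1,\ldots,t_r)\subset K\subset F_r$, where $F_j=k((t_1))\cdots((t_j))$. (In the finitely generated case, expand at a smooth rational point of a model.) Let $\ell\neq p$ be prime and let $\nu$ be the norm form of the extension of $k$ of degree $\ell$. If $i\geq1$, put
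$$f=t_iz^\ell+\sum_{0\leq j_1,\ldots,j_{i-1}<\ell}t_1^{j_1}\cdots t_{i-1}^{j_{i-1}}\,\nu(y_{j_1,\ldots,j_{i-1}}),$$
where each $y_{j_1,\ldots,j_{i-1}}$ is a block of $\ell$ variables. If $i=0$, let $f$ be the restriction of $\nu$ to a plane. In both cases $f$ defines a hypersurface $Z$ of degree $\ell$ in $\PP^{\ell^i}$.

In an extension of $F_i$ of degree prime to $\ell$, the form $\nu$ stays anisotropic over the residue field of the rank $i$ valuation, and the nonzero terms of $f$ have distinct values modulo $\ell$. So $Z$ has no point there, and $N_0(Z/F_i)\subset\ell\ZZ$. Since $Z$ is proper and residues commute with norms, the iterated residue $K^M_q(F_r)\to K^M_0(F_i)=\ZZ$ sends $N_q(Z/F_r)$ into $N_0(Z/F_i)$. But it sends $\{t_{i+1},\ldots,t_r\}$ to $\pm1$. So this symbol is not in $N_q(Z/K)$.
\end{proof}

\begin{theorem}\label{main}
Let $K$ be a finitely generated field of characteristic $p$ or a local field of characteristic $p$. Then $K$ is $C_i^q$ if and only if $i+q\geq\dim K$.
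\end{theorem}
\begin{proof}
The condition is necessary by Lemma \ref{converse}. Assume that $i+q\geq r+1$. If $q\geq r+1$, then $K$ is $C_0^q$ by \eqref{C0}, hence $C_i^q$. So let $q\leq r$. The finite extensions of $K$ are fields of the same kind. Thus it is enough to show that $N_q(Z/K)=K^M_q(K)$ for a hypersurface $Z\subset\PP^n_K$ of degree $d$ with $d^{r-q+1}\leq n$.

Suppose that $K$ is local. For $q=0$ this is Lang's theorem that $K$ is $C_2$ [L]. For $q=1$ it follows from Proposition \ref{koszul} and Theorem \ref{euler}.

Suppose that $K$ is finitely generated. Take a symbol $u=\{a_1,\ldots,a_q\}$ with $p$-independent entries, and let $K_0$ be as in Proposition \ref{pind}. Apply Lemma \ref{tsen} to $K/K_0$, with $s=r-q$. We get a $K_0$-scheme $X$ with $e(X)=1$. Since $K_0$ has transcendence degree $q$, Theorem \ref{euler} gives $u=\sum_j\N_{F_j/K_0}(u_j)$ in $K^M_q(K_0)$, with $X(F_j)\neq\emptyset$. Then, in $K^M_q(K)$, $u$ is a sum of norms from the fields $K\otimes_{K_0}F_j$, and $Z$ has a point in each of them. So $u\in N_q(Z/K)$. By Proposition \ref{pind}, these symbols generate $K^M_q(K)$.
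\end{proof}

Theorem \ref{euler} applies to every proper variety with $\chi(X,\cO_X)=\pm1$, not only to hypersurfaces. For Severi--Brauer varieties it gives the following statement. When $K$ is a global function field, this is the classical surjectivity of the reduced norm.

\begin{corollary}
For every central simple $K$-algebra $A$, the group $K^M_r(K)$ is generated by the norms from the finite splitting fields of $A$.
\end{corollary}

\bigskip

\noindent{\bf References}
\medskip

[B] C.-N. Beli, ``A representation theorem for the $p^n$ torsion of the Brauer group in characteristic $p$'', arXiv preprint (2017).

[CM] J.-L. Colliot-Th\'el\`ene, D. Madore, ``Surfaces de Del Pezzo sans point rationnel sur un corps de dimension cohomologique un'', J. Inst. Math. Jussieu 3 (2004).

[ELW] H. Esnault, M. Levine, O. Wittenberg, ``Index of varieties over Henselian fields and Euler characteristics of coherent sheaves'', J. Algebraic Geom. 24 (2015).

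[EP] A. J. Engler, A. Prestel, ``Valued Fields'', Springer (2005).

[FJ] M. Fried, M. Jarden, ``Field Arithmetic'', 3rd edition, Springer (2008).

[GK] F. Gambardella, K. Kartas, ``Transfer principles and the Kato--Kuzumaki conjecture'', arXiv:2603.01815 (2026).

[GS] P. Gille, T. Szamuely, ``Central Simple Algebras and Galois Cohomology'', 2nd edition, Cambridge University Press (2017).

[H] O. Haution, ``Integrality of the Chern character in small codimensions'', Adv. Math. 231 (2012).

[HHK] D. Harbater, J. Hartmann, D. Krashen, ``Local-global principles for Galois cohomology'', Comment. Math. Helv. 89 (2014).

[I] D. Izquierdo, ``On a conjecture of Kato and Kuzumaki'', Algebra Number Theory 12 (2018).

[J] J.-P. Jouanolou, ``Th\'eor\`emes de Bertini et applications'', Birkh\"auser (1983).

[KK] K. Kato, T. Kuzumaki, ``The dimension of fields and algebraic $K$-theory'', J. Number Theory 24 (1986).

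[KS] K. Kato, S. Saito, ``Unramified class field theory of arithmetical surfaces'', Ann. of Math. 118 (1983).

[Ku] F.-V. Kuhlmann, ``The algebra and model theory of tame valued fields'', J. Reine Angew. Math. 719 (2016).

[L] S. Lang, ``On quasi algebraic closure'', Ann. of Math. 55 (1952).

[M] A. S. Merkurjev, ``Simple algebras and quadratic forms'', Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

[SGA4] M. Artin, A. Grothendieck, J.-L. Verdier, ``Th\'eorie des topos et cohomologie \'etale des sch\'emas'', Tome 3, Lecture Notes in Math. 305, Springer (1973).

[St] The Stacks Project, {\tt https://stacks.math.columbia.edu}.

[W] O. Wittenberg, ``Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano'', Duke Math. J. 164 (2015).

\end{document}
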